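\documentclass[oneside,12pt]{amsart}
\usepackage{amssymb}

\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{corollary*}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}

\newcommand{\mF}{\mathcal{F}}
\newcommand{\V}{\mathfrak{V}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fcd}{\mathcal{F}\mathrm{cd}}
\newcommand{\FH}{\mathcal{F}\mathrm{H}}
\newcommand{\ugd}{\underline{\mathrm{gd}}}
\newcommand{\cd}{\mathrm{cd}}
\newcommand{\HF}{\mathrm{H}\mathfrak{F}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\hh}{\mathfrak{h}}

\title[Relative dimension and contractible complexes]{Relative cohomological dimension and actions on finite dimensional contractible complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
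\begin{abstract}
We construct an infinite finitely generated group that has cohomological dimension two relative to its finite subgroups, and that has a finite orbit whenever it acts on a finite dimensional contractible CW-complex. Finite relative cohomological dimension therefore does not yield a proper action on such a complex, nor even membership of Kropholler's hierarchy. We also characterize algebraically the groups that act on such a complex with stabilizers of prime power order. It follows that a proper action does exist when the subgroups of prime power order have bounded length.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns a question about the invariants studied by Degrijse in \cite{Degrijse}. Let $G$ be a discrete group and write $\mF$ for its family of finite subgroups. A $G$-CW-complex is proper if its stabilizers lie in $\mF$. Let $n_G$ be the least dimension of a contractible proper $G$-CW-complex, and let $\ugd(G)$ be the least dimension of a model for $\underline{E}G$, where in addition all finite subgroups must have contractible fixed point sets. Finally, let $\Fcd(G)$ be the cohomological dimension of $G$ relative to $\mF$, introduced by Nucinkis \cite{Nucinkis99}. By \cite{KW} one has
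\[ \Fcd(G)\leq n_G\leq \ugd(G). \]
One would like to know to what extent these inequalities can be reversed, that is, whether
\begin{equation}\label{eq: implications}
\Fcd(G)<\infty \ \overset{?}{\Longrightarrow}\ n_G<\infty \ \overset{?}{\Longrightarrow}\ \ugd(G)<\infty .
\end{equation}
The second implication is the conjecture of Kropholler and Mislin (see \cite{KM}, \cite{GN}), and the composite was conjectured by Nucinkis \cite{Nucinkis00}. The first implication is recorded as an open problem in \cite{Degrijse} and \cite{Gandini}. Both hold when there is a bound on the lengths of chains of finite subgroups (see \cite{Luck}, \cite{Nucinkis00} and \cite[Th.~A]{Degrijse}).

The groups with $n_G<\infty$ form the first level of Kropholler's hierarchy \cite{Kropholler}. Its level $\mathrm{H}_0\mathfrak{F}$ consists of the finite groups. For an ordinal $\alpha>0$, a group lies in $\mathrm{H}_\alpha\mathfrak{F}$ if it acts on a finite dimensional contractible complex with stabilizers in lower levels. The union of all levels is denoted by $\HF$. We show that the first implication in (\ref{eq: implications}) is false, and that it stays false when the first level is replaced by the whole hierarchy.

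\begin{thma}
Every non-elementary hyperbolic group that acts properly and cocompactly on a CAT(0) cube complex has an infinite quotient $G$ with the following properties.
\begin{itemize}
\item[(1)] $\Fcd(G)=2$.
\item[(2)] Every finite dimensional $\F_2$-acyclic $G$-CW-complex contains a finite orbit.
\end{itemize}
\end{thma}

No condition is imposed on the stabilizers in (2). Starting from a free group of rank two, we obtain the following.

\begin{corollary*}
There is a $2$-generator group $G$ with $\Fcd(G)=2$ that does not belong to $\HF$. In particular, $n_G=\infty$.
\end{corollary*}

A fortiori $\ugd(G)=\infty$. Being finitely generated, $G$ is not locally in $\HF$ either, although it is of type $\Phi$ in the sense of Talelli \cite{Talelli} (see Lemma \ref{lemma: phi}). By a theorem of St John-Green \cite{SJG}, its dimension $\underline{\cd}_{co\mathcal{M}}(G)$ for cohomological Mackey functors also equals two.

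The closest earlier result is the construction by Arzhantseva, Bridson, Januszkiewicz, Leary, Minasyan and \'{S}wi\k{a}tkowski \cite{ABJLMS} of infinite groups with a global fixed point in every finite dimensional contractible complex. As they do, we use direct limits of hyperbolic groups and derive (2) from Smith theory. Their construction gives no bound on any cohomological dimension. Other familiar groups outside $\HF$, such as Thompson's group $F$ and the first Grigorchuk group (see \cite{Kropholler}, \cite{Gandini}), have infinite rational cohomological dimension, and hence infinite $\Fcd$.

To obtain (1), we keep all the hyperbolic groups in the sequence cubulated. We show that such a group has, for any prime $p$, a subgroup of index prime to $p$ that splits with quasiconvex vertex groups. Dehn filling makes these vertex groups finite. A transfer argument then shows that the quotient map is $p$-locally zero in relative cohomology above degree one.

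The obstruction in Theorem A comes from large $2$-subgroups. Our second result shows that prime power subgroups of unbounded length are needed in any example. Let $\mF_p$ be the family of finite $p$-subgroups of $G$, and let $l_p(G)$ be the supremum of the lengths of chains in $\mF_p$. Let $\cd_p(G)$ be the Bredon cohomological dimension of $G$ over $\F_p$ for the family $\mF_p$.

\begin{thmb}
A group $G$ acts on a finite dimensional contractible complex with stabilizers of prime power order if and only if
\[ \Fcd(G)<\infty \quad\mbox{and}\quad \sup_p \cd_p(G)<\infty. \]
Moreover, $\cd_p(G)\leq \Fcd(G)+l_p(G)$ for every prime $p$. Hence, if $\sup_p l_p(G)<\infty$, then $\Fcd(G)<\infty$ if and only if $n_G<\infty$.
\end{thmb}

Actions with prime power stabilizers were studied by Leary and Nucinkis in \cite{LN}. The last statement applies to groups of infinite length, for example to those whose finite subgroups all have square-free order. We do not settle the Kropholler--Mislin conjecture: the groups of Theorem A do not satisfy its hypothesis.

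\section{Preliminaries}

\subsection*{Relative cohomology}
In a $G$-CW-complex, the stabilizer of a cell fixes that cell pointwise. For a $G$-module $M$ one has (see \cite[Sec.~3]{Degrijse})
\[ \FH^n(G,M)=\mathrm{H}^n\big(\Hom_G(C_\ast(\underline{E}G),M)\big), \]
and $\Fcd(G)$ is the supremum of the degrees in which these groups can be non-zero. If $L$ has finite index in $G$, then $\underline{E}G$ is a model for $\underline{E}L$. Summing cochains over $G/L$ shows that $[G:L]$ annihilates the kernel of the restriction map $\FH^n(G,M)\to\FH^n(L,M)$.

Let $E(G)$ be the nerve of the poset of non-empty finite subsets of $G$. For a finite subgroup $F$, the $F$-invariant subsets form a non-empty directed poset. So $E(G)$ is a model for $\underline{E}G$. It is functorial for all group homomorphisms, and as a simplicial set it commutes with direct limits.

\begin{lemma}\label{lemma: transfer}
Let $\varphi:\Gamma\to\Gamma'$ be a homomorphism. Suppose that a finite index subgroup $L$ of $\Gamma$ acts without inversions on a tree $T$, and that $\varphi$ maps all vertex stabilizers to finite groups. Then, for every $\Gamma'$-module $M$ and every $n\geq 2$, the index $[\Gamma:L]$ annihilates the image of
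$\varphi^\ast:\FH^n(\Gamma',M)\to\FH^n(\Gamma,M)$.
\end{lemma}
\begin{proof}
Finite subgroups of $L$ have contractible fixed point sets in $T$, and the stabilizers of $T$ have contractible fixed point sets in $E(\Gamma')$. Hence there are $L$-maps $E(L)\to T\to E(\Gamma')$. Any two $L$-maps $E(L)\to E(\Gamma')$ are $L$-homotopic. As $T$ has dimension one, the map $\FH^n(\Gamma',M)\to\FH^n(L,M)$ is zero. So the image of $\varphi^\ast$ lies in the kernel of restriction to $L$.
\end{proof}

\begin{lemma}\label{lemma: milnor}
Let $G$ be the direct limit of a sequence of epimorphisms $\Gamma_0\to\Gamma_1\to\cdots$, and let $M$ be a $G$-module. There are exact sequences
\[ 0\to {\varprojlim}^1\, \FH^{n-1}(\Gamma_i,M)\to\FH^n(G,M)\to\varprojlim \FH^n(\Gamma_i,M)\to 0. \]
\end{lemma}
\begin{proof}
Let $X_i$ be the quotient of the simplicial set $E(\Gamma_i)$ by the kernel of $\Gamma_i\to G$. Then $G$ acts on $X_i$ with finite stabilizers, and $\Hom_G(C_\ast(X_i),M)$ computes $\FH^\ast(\Gamma_i,M)$. Each element of the kernel dies in some $\Gamma_j$, so $\varinjlim X_i=E(G)$. Fixed points of a finite group $F$ commute with direct limits, so $\varinjlim X_i^F=E(G)^F$ is contractible. The mapping telescope of the $X_i$ is therefore a model for $\underline{E}G$, and the sequences are its Milnor sequences.
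\end{proof}

\subsection*{Cubulated hyperbolic groups}
A group is \emph{cubulated} if it acts properly and cocompactly on a CAT(0) cube complex. A hyperbolic group is cubulated if and only if it is virtually compact special (see \cite[Th.~1.1]{Agol} and \cite[Lemma~7.14]{Wise}). Denote by $\V$ the class of non-elementary cubulated hyperbolic groups without non-trivial finite normal subgroups. A non-elementary cubulated hyperbolic group has a largest finite normal subgroup, and the quotient by it lies in $\V$. We call a subgroup of a hyperbolic group \emph{thin} if it is quasiconvex and has infinite index.

We use the following facts about a group $\Gamma\in\V$.
\begin{itemize}
\item[(a)] Quasiconvex subgroups are separable and are virtual retracts, and a finite index subgroup of $\Gamma$ embeds in a right-angled Artin group (see \cite{HW}, \cite{Haglund}). So $\Gamma$ has a torsion-free normal subgroup of finite index that is residually a finite $q$-group for every prime $q$, and that maps onto a non-abelian free group.
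\item[(b)] The cube complex can be chosen \emph{essential}, meaning that every half-space contains points arbitrarily far from its hyperplane (see \cite[Sec.~3]{CS}). The hyperplane stabilizers are then thin.
\item[(c)] Every non-trivial conjugacy class is infinite.
\end{itemize}
An element $z$ of infinite order lies in a unique maximal virtually cyclic subgroup, denoted by $E_\Gamma(z)$. If $\mathcal{P}$ is a finite almost malnormal collection of thin subgroups, possibly empty, then $\Gamma$ is hyperbolic relative to $\mathcal{P}$ by \cite[Th.~7.11]{Bowditch}. In this situation:
\begin{itemize}
\item[(d)] There is an element $z$ of infinite order with $E_\Gamma(z)=\langle z\rangle$ such that $\Gamma$ is hyperbolic relative to $\mathcal{P}\cup\{\langle z\rangle\}$ (see \cite[Sec.~3]{AMO} and \cite{Osin06}).
\end{itemize}

\subsection*{Dehn filling and small cancellation}
The \emph{height} of a subgroup $H\leq\Gamma$ is the largest number of distinct cosets $g_iH$ for which $\bigcap g_iHg_i^{-1}$ is infinite. It is zero exactly when $H$ is finite, and it is finite when $H$ is quasiconvex in a hyperbolic group \cite{GMRS}. A \emph{filling} of $\Gamma$ along $\mathcal{P}=\{P_1,\ldots,P_m\}$ is the quotient of $\Gamma$ by the normal closure of subgroups $N_i\lhd P_i$. We say that a statement holds for \emph{deep} fillings if there are finite index subgroups $P_i'\leq P_i$ such that it holds whenever each $N_i$ has finite index in $P'_i$. When the $P_i$ are residually finite, deep fillings avoid any prescribed finite set of non-trivial elements.

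\begin{theorem}\label{th: filling} Let $\Gamma$ be a cubulated hyperbolic group.
\begin{itemize}
\item[(1)] {\rm (Agol--Groves--Manning \cite[Appendix]{Agol})} Let $H$ be an infinite quasiconvex subgroup. There is a finite almost malnormal collection $\mathcal{P}$ of quasiconvex subgroups, each with a finite index subgroup conjugate into $H$, such that in every deep filling along $\mathcal{P}$ the image of $H$ is quasiconvex and has smaller height than $H$.
\item[(2)] {\rm (Wise \cite[Ch.~12]{Wise}, see also \cite{AGM})} Deep fillings along a finite almost malnormal collection of quasiconvex subgroups are hyperbolic and cubulated.
\item[(3)] {\rm (Osin \cite[Th.~1.1]{Osin07})} Let $\Gamma$ be hyperbolic relative to $\{P_i\}$. If the subgroups $N_i\lhd P_i$, of any index, avoid a certain finite set of non-trivial elements, then the groups $P_i/N_i$ embed in the filling, which is hyperbolic relative to them.
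\end{itemize}
\end{theorem}

We also need the following form of a theorem of Futer and Wise. We write $\mathcal{N}_D$ for closed $D$-neighborhoods in the CAT(0) metric.

\begin{theorem}\label{th: FW}
Let $\Lambda$ be a non-elementary hyperbolic group acting properly and cocompactly on a CAT(0) cube complex $X$, and let $K$ be a torsion-free normal subgroup of finite index. There are $D,\varepsilon>0$ with the following property. Let $r_1,\ldots,r_k\in K$ have axes $\rho_1,\ldots,\rho_k$ and least translation length $\ell\geq D/\varepsilon$. Suppose that $\rho_i\cap\mathcal{N}_D(Z)$ has length at most $\varepsilon\ell$ whenever $Z$ is a hyperplane, and whenever $Z=g\rho_j$ with $g\in \Lambda$ and either $j\neq i$ or $g\notin\langle r_i\rangle$. Then $\Lambda/\langle\!\langle r_1,\ldots,r_k\rangle\!\rangle$ is non-elementary, hyperbolic and cubulated.
\end{theorem}

That the quotient is non-elementary and hyperbolic is part of small cancellation theory over hyperbolic groups (see \cite{Olshanskii} and \cite{Coulon}). The cubulation comes from \cite[Th.~3.5]{FW}. That theorem cubulates the group of a compact $C'(1/20)$ cubical presentation in which every relator $Y$ deformation retracts to a closed geodesic, and every hyperplane of $Y$ has contractible complement and an embedded carrier of diameter less than $1/20$ of the systole of $Y$. We apply it to $K\backslash X$. For each of the finitely many $K$-conjugacy classes of $\Lambda$-conjugates $r$ of the $r_i$, take as $Y$ the quotient by $\langle r\rangle$ of the cubical convex hull of the axis. This hull lies within a uniform distance of the axis \cite{Haglund}. So for large $D$ and small $\varepsilon$, our hypothesis gives the required bounds on pieces and carriers. The complement of a hyperplane $\hh$ in $Y$ is the convex region between $\hh$ and $r\hh$. Hence the image of $K$ is cubulated, and so is its finite extension.

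\section{Quotients of cubulated hyperbolic groups}

We describe two ways of passing to a quotient without leaving $\V$. The first is a version of Wise's virtually special quotient theorem \cite[Ch.~12]{Wise}. We deduce it by the induction of \cite[Appendix]{Agol}, because we need to know that the quotient lies in $\V$.

\begin{proposition}\label{prop: finite}
Let $\Gamma\in\V$, let $H_1,\ldots,H_k$ be thin subgroups and let $K$ be a normal subgroup of finite index. Then $\Gamma$ has a quotient $\bar\Gamma\in\V$, with kernel contained in $K$, in which every $H_i$ has finite image.
\end{proposition}
\begin{proof}
We first reduce to the case $k=1$. We may discard finite subgroups, and replace any $H_i$ by a conjugate of a finite index subgroup. The limit sets of $H_1$ and $H_2$ are proper closed subsets of $\partial\Gamma$. Conjugating $H_2$ by a high power of a suitable element makes them disjoint. After passing to torsion-free subgroups we then have $H_1\cap H_2=1$. By Gitik's combination theorem \cite{Gitik}, finite index subgroups $H'_i\leq H_i$ that contain no short non-trivial elements generate a quasiconvex subgroup $H_1'\ast H_2'$. Shrinking $H_1'$ once more ensures that this subgroup has infinite index. It can then replace $H_1$ and $H_2$.

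So let $H$ be a single thin subgroup. We use induction on its height $h$, the case $h=0$ being trivial. By (a), we may shrink $K$ so that $\Gamma/K$ is non-abelian and $[\Gamma:HK]>h$. Take $\mathcal{P}$ from Theorem \ref{th: filling}(1) and $z$ from (d). Let $\bar\Gamma$ be a deep filling along $\mathcal{P}$ with all $N_i\leq K$. It is hyperbolic and cubulated, and the image $\bar H$ of $H$ is quasiconvex of height less than $h$.

Apply Theorem \ref{th: filling}(3) to $\mathcal{P}\cup\{\langle z\rangle\}$, using the trivial subgroup of $\langle z\rangle$. It shows that $\langle z\rangle$ embeds in $\bar\Gamma$ as an almost malnormal subgroup. A finite normal subgroup of $\bar\Gamma$ commutes with a power of $z$, so it lies in $\langle z\rangle$ and is trivial. If $\bar\Gamma$ were virtually cyclic, it would equal $\langle z\rangle$, which is impossible since it maps onto $\Gamma/K$. Hence $\bar\Gamma\in\V$.

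If $\bar H$ had finite index, then its height would equal its index, which is at least $[\Gamma:HK]>h$. So $\bar H$ is thin, and we finish by applying the induction hypothesis to $\bar\Gamma$, $\bar H$ and the image of $K$.
\end{proof}

The second is a virtual form, inside $\V$, of Ol'shanskii's common quotient theorem \cite{Olshanskii}. Relators of a similar shape are used in Arenas' cubical Rips construction \cite{Arenas}.

\begin{proposition}\label{prop: common}
Let $\Gamma_1,\Gamma_2\in\V$. Then $\Gamma_1$ has a quotient in $\V$ that contains a quotient of $\Gamma_2$ as a subgroup of finite index.
\end{proposition}
\begin{proof}
Let $\Lambda=\Gamma_1\ast\Gamma_2$, and let $X_j$ be an essential cube complex for $\Gamma_j$. Join copies of $X_1$ and $X_2$ by edges in the pattern of the Bass--Serre tree. This gives a CAT(0) cube complex $X$ on which $\Lambda$ acts properly and cocompactly.

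\medskip
\noindent\textbf{A. There is a torsion-free normal subgroup $K$ of finite index in $\Lambda$ with $\Gamma_1K=\Lambda$.}

Choose a homomorphism with torsion-free kernel from $\Gamma_2$ to a non-abelian simple alternating group $A$. By (a), some torsion-free normal subgroup $J$ of finite index in $\Gamma_1$ maps onto $A$. Let $J'$ be the intersection of the $\Gamma_1$-conjugates of the kernel. Then $J/J'$ is a direct power of $A$, so $A$ embeds in $\Gamma_1/J'$. Let $K$ be the kernel of the resulting map $\Lambda\to\Gamma_1/J'$. It is torsion-free because finite subgroups of $\Lambda$ are conjugate into the factors.

\medskip
\noindent\textbf{B. Choice of relators.}

By Proposition \ref{prop: finite}, $\Gamma_j$ has a quotient in $\V$, with torsion-free kernel, in which all hyperplane stabilizers of $X_j$ become finite. Choose $z$ in this quotient as in (d), and let $a_j\in K\cap\Gamma_j$ be a non-trivial power of a lift of $z$. No non-trivial power of $a_j$ stabilizes a hyperplane of $X$. The group $E_j=E_\Lambda(a_j)=E_{\Gamma_j}(a_j)$ embeds in $\langle z\rangle$, so it is infinite cyclic. Let $\alpha_j$ be an axis of its generator, and let $\mathcal{L}$ be the set of $\Lambda$-translates of $\alpha_1$ and $\alpha_2$. The stabilizer of $\alpha_j$ is $E_j$, and $\alpha_1$ and $\alpha_2$ lie in different orbits.

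For every $R$ there is a bound on the length of $\lambda\cap\mathcal{N}_R(Z)$, where $\lambda\in\mathcal{L}$ and $Z$ is a hyperplane or a different line of $\mathcal{L}$. Indeed, these sets $Z$ form a locally finite family. So a long overlap forces a non-trivial element of the stabilizer of $\lambda$ to stabilize $Z$, which is impossible.

Choose $b_j\in (K\cap\Gamma_j)\setminus E_j$. Since $E_1$ and $E_2$ have infinite index, $K$ is generated by elements $x_1,\ldots,x_k$ outside $E_1\cup E_2$. Let $s\geq 3$ and $M$ be large integers. For $1\leq i\leq k$ and $j=1,2$, take a relator
\[ r_{ij}=x_i\,a_j^{m_1}\,b_j\,a_j^{m_2}\,b_j\cdots b_j\,a_j^{m_s}\in K. \]
The exponents depend on $(i,j)$, and are chosen so that each of the numbers $M(2ks+t)$, $1\leq t\leq 2ks$, occurs exactly once among all the relators.

\medskip
\noindent\textbf{C. The relators satisfy the hypothesis of Theorem \ref{th: FW}.}

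Fix $D$ and $\varepsilon$ as in that theorem. Below, $O(1)$ denotes a bound independent of $s$ and $M$. The powers of a relator $r$ trace out a path made of long segments on lines of $\mathcal{L}$, joined by arcs of length $O(1)$. Consecutive lines are distinct, so they have bounded overlap. For large $M$, hyperbolicity implies that this path stays within distance $O(1)$ of an axis $\rho$ of $r$. Thus $\rho$ is divided $\langle r\rangle$-equivariantly into \emph{blocks}. A block with exponent $m$ runs within $O(1)$ of a line of $\mathcal{L}$, and its length is $m|a_j|+O(1)$, where $|a_j|$ is the translation length.

For $Z$ a hyperplane or a line of $\mathcal{L}$ and $R=O(1)$, the set $\rho\cap\mathcal{N}_R(Z)$ is an interval, by convexity. It has length $O(1)$ unless $Z$ is the line of a block, in which case it agrees with that block up to $O(1)$. In particular, overlaps of $\rho$ with hyperplanes have length $O(1)$.

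Now let $\rho'$ be the axis of a relator $r'$, and suppose that $\mathcal{N}_D(g\rho')$ contains four consecutive blocks $\beta_1,\ldots,\beta_4$ of $\rho$, with lines $\lambda_1,\ldots,\lambda_4$. By the previous paragraph, these are also the lines of consecutive blocks $\beta_1',\ldots,\beta_4'$ of $g\rho'$. Moreover, $\beta'_2$ and $\beta_3'$ have the same lengths as $\beta_2$ and $\beta_3$ up to $O(1)$. Distinct exponents differ by at least $M$, so for large $M$ the corresponding exponents are equal. Hence $r'=r$, and some $h\in g\langle r\rangle$ carries $\beta_2$ to $\beta_2'$. The two neighbors of $\beta_2$ have different exponents, so $h$ carries $\beta_3$ to $\beta_3'$. Then $h$ stabilizes both $\lambda_2$ and $\lambda_3$. It follows that $h=1$ and $g\in\langle r\rangle$.

All other overlaps are therefore at most five times as long as the longest block. Any two exponents differ by a factor of at most two, and each relator has $s$ blocks per period. So these overlaps have length $O(1)\ell/s$. We obtain the hypothesis by choosing first $s$ and then $M$ large.

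\medskip
Let $\bar\Lambda$ be the quotient of $\Lambda$ by the relators. They express each $x_i$ both as an element of $\Gamma_1$ and as an element of $\Gamma_2$. So the image of $K$ is contained in the images of both factors. Hence the image of $\Gamma_2$ has finite index, and $\Gamma_1$ maps onto $\bar\Lambda$ by A. The quotient of $\bar\Lambda$ by its largest finite normal subgroup is the required group.
\end{proof}

\section{Splittings in index prime to $p$}

It is well known that a group in $\V$ has a finite index subgroup that splits. For integral coefficients in Lemma \ref{lemma: transfer} we need control over the index.

\begin{lemma}\label{lemma: sylow}
Let $\Gamma\in\V$, let $p$ be a prime and let $\Xi$ be a finite set of non-trivial elements of $\Gamma$. Then some subgroup of finite index prime to $p$ is disjoint from $\Xi$.
\end{lemma}
\begin{proof}
Fix a prime $q\neq p$ and a normal subgroup $J$ of finite index that is residually a finite $q$-group. By (c), each $\xi\in\Xi$ has infinitely many $J$-conjugates. So there is a characteristic subgroup $J'$ of $q$-power index in $J$ such that the image $\bar\xi$ in $\Gamma/J'$ of each $\xi\in\Xi$ has more than $|\Xi|$ conjugates under $V=J/J'$.

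Let $S$ be a Sylow $p$-subgroup of $\Gamma/J'$. Since $S\cap V=1$, the group $S$ contains at most one element of the coset $\bar\xi V$, and hence at most one $V$-conjugate of $\bar\xi$. So the proportion of elements $v\in V$ with $v\bar\xi v^{-1}\in S$ is less than $1/|\Xi|$. It follows that some conjugate $v^{-1}Sv$ contains none of the $\bar\xi$. We take its preimage in $\Gamma$.
\end{proof}

\begin{proposition}\label{prop: split}
Let $\Gamma\in\V$ and let $p$ be a prime. Then $\Gamma$ has a subgroup $L$ of finite index prime to $p$ that acts cocompactly and without inversions on a tree, with vertex stabilizers that are thin in $\Gamma$.
\end{proposition}
\begin{proof}
Let $X$ be an essential cube complex for $\Gamma$, and let $\hh$ be a hyperplane with stabilizer $H$. Since $H$ acts cocompactly on $\hh$, the set
\[ \Xi=\{g\in\Gamma \mid g\hh\neq\hh \mbox{ and } g\hh\cap\hh\neq\emptyset\} \]
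is a finite union of double cosets $Hg_iH$ with $g_i\notin H$. By separability, there is a normal subgroup $K$ of finite index such that $HK$ contains no $g_i$. Then $K\cap\Xi=\emptyset$.

Proposition \ref{prop: finite} gives a quotient $\bar\Gamma\in\V$, with kernel in $K$, in which $H$ has finite image. The image of $\Xi$ in $\bar\Gamma$ is a finite set of non-trivial elements. Apply Lemma \ref{lemma: sylow} to this set and take the preimage in $\Gamma$. We obtain a subgroup $L$ of finite index prime to $p$ with $L\cap\Xi=\emptyset$.

The hyperplanes in the orbit $L\hh$ are now pairwise disjoint. So $L$ acts on their dual tree, with one orbit of edges. We subdivide this tree to remove inversions. A vertex then corresponds to a hyperplane in $L\hh$ or to the closure of a complementary region. These sets are convex and form a locally finite family. So each vertex stabilizer acts cocompactly on the corresponding set, and is quasiconvex. Each of the sets lies in a closed half-space. As $X$ is essential, the stabilizers have infinite index.
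\end{proof}

\section{A group of relative dimension two outside $\HF$}

Say that a group has property $(S_n)$ if it is generated by elements $s_1,\ldots,s_{n+1}$, any $n$ of which generate a finite $2$-group. This property passes to quotients. The next lemma is the argument of \cite{ABJLMS}.

\begin{lemma}\label{lemma: helly}
A group with property $(S_n)$ has a fixed point whenever it acts on an $\F_2$-acyclic complex $X$ of dimension less than $n$.
\end{lemma}
\begin{proof}
By Smith theory \cite[VII.10]{Brown}, any intersection of at most $n$ of the subcomplexes $X^{s_i}$ is non-empty and $\F_2$-acyclic. If all $n+1$ had empty intersection, then their union would have the $\F_2$-homology of $S^{n-1}$. But a subcomplex of $X$ carries no non-zero reduced $(n-1)$-cycle, since $X$ is acyclic and has no $n$-cells.
\end{proof}

Hyperbolic groups with property $(S_n)$ are constructed in \cite{ABJLMS}. We need cubulated ones, which we obtain from an equivariant version of Osajda's construction of hyperbolic Coxeter groups \cite{Osajda}.

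\begin{proposition}\label{prop: simplex}
For every $n\geq 2$ there is a group $\Delta_n\in\V$ with property $(S_n)$.
\end{proposition}
\begin{proof}
By induction on $n\geq 1$ we construct
\begin{itemize}
\item[-] a finite graph $\Omega$ that is not complete and has no induced $4$-cycle;
\item[-] a finite $2$-group $P=\langle s_1,\ldots,s_n\rangle$ acting vertex-transitively on $\Omega$;
\item[-] a vertex $v$ whose orbit under $P_T=\langle s_i\mid i\in T\rangle$ is a clique for every $T\subsetneq\{1,\ldots,n\}$.
\end{itemize}
For $n=1$, let $P$ have order two and interchange two non-adjacent vertices.

Given these data, let $W$ be the right-angled Coxeter group of $\Omega$. It is infinite, hyperbolic by Moussong's criterion (see \cite{Davis}), and residually a finite $2$-group. The group $\Delta=W\rtimes P$ acts properly and cocompactly on the Davis complex $\Sigma$. This is a CAT(0) cube complex with vertex set $W$, and $P$ fixes the vertex $1$. Put $s_{n+1}=v\in W$. Then $s_1,\ldots,s_{n+1}$ generate $\Delta$. A proper subset of them lies in $P$ or in one of the groups $\langle P_Tv\rangle\rtimes P_T$. So it generates a finite $2$-group, and the orbit of $1$ under this group lies in a cube of $\Sigma$. In particular, $\Delta$ has property $(S_n)$.

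For $n\geq 2$, Lemma \ref{lemma: helly} shows that $\Delta$ cannot act properly on a line, so it is non-elementary. We let $\Delta_n$ be its quotient by its largest finite normal subgroup.

It remains to construct the data for $n+1$. Let $\Theta$ be the graph with vertex set $W$ in which two vertices are adjacent if they lie in a common cube. This happens exactly when the hyperplanes separating them cross pairwise. We claim that $\Theta$ has no induced $4$-cycle $u_1,u_2,u_3,u_4$. Otherwise, two disjoint hyperplanes $\hh_1,\hh_3$ separate $u_1$ from $u_3$, and both $u_2$ and $u_4$ lie between them. The same holds for $u_2$ and $u_4$, with disjoint hyperplanes $\hh_2,\hh_4$. So we may assume that each $\hh_i$ separates $u_i$ from the other three vertices. Reading indices modulo $4$, both $\hh_i$ and $\hh_{i+1}$ cut a cube containing $u_i$ and $u_{i+1}$. Hence they cross, and they are labelled by adjacent vertices of $\Omega$. The disjoint hyperplanes $\hh_{i-1}$ and $\hh_{i+1}$ are dual to edges at $u_i$, so their labels are distinct and non-adjacent. The four labels form an induced $4$-cycle in $\Omega$, which proves the claim.

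Choose a subgroup $K\leq W$ that is normal and of $2$-power index in $\Delta$, and has no non-trivial element within distance $4$ of $1$ in $\Theta$. Then closed paths of length at most $4$ in $K\backslash\Theta$ lift to closed paths in $\Theta$. So $K\backslash\Theta$ has no induced $4$-cycle, and it is not complete because $\Theta$ has vertices at distance two. The graph $K\backslash\Theta$, the group $\Delta/K$ with generators $s_1,\ldots,s_{n+1}$, and the image of the vertex $1$ are the required data.
\end{proof}

\begin{proof}[Proof of Theorem A]
Let $\Gamma_0\in\V$ be the quotient of the given group by its largest finite normal subgroup. Let $p_1,p_2,\ldots$ be a sequence of primes in which every prime occurs infinitely often. Suppose that $\Gamma_{i-1}\in\V$ has been defined. By Proposition \ref{prop: split}, it has a subgroup $L_i$ of finite index $e_i$ prime to $p_i$ that acts on a tree with finitely many conjugacy classes of vertex stabilizers, all of them thin. We apply Proposition \ref{prop: finite} to these stabilizers, and then Proposition \ref{prop: common} to the resulting group and $\Delta_{i+1}$. This gives a quotient $\Gamma_i\in\V$ of $\Gamma_{i-1}$ such that
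\begin{itemize}
\item[(i)] the vertex stabilizers of $L_i$ have finite image in $\Gamma_i$;
\item[(ii)] a finite index subgroup of $\Gamma_i$ has property $(S_{i+1})$.
\end{itemize}
Let $G=\varinjlim\Gamma_i$. If $G$ were finite, then it would be finitely presented and hence equal to some $\Gamma_i$. So $G$ is infinite.

By (ii), for every $i$ some finite index subgroup of $G$ has property $(S_{i+1})$. By Lemma \ref{lemma: helly}, this subgroup fixes a point in every $\F_2$-acyclic $G$-CW-complex of dimension at most $i$. This proves (2).

Let $M$ be a $G$-module and $n\geq 2$. By (i) and Lemma \ref{lemma: transfer}, the image of
\[ \FH^n(\Gamma_j,M)\to\FH^n(\Gamma_i,M) \]
is annihilated by each of $e_{i+1},\ldots,e_j$. For fixed $i$ and large $j$, these integers have greatest common divisor $1$, so the map is zero. Hence both $\varprojlim$ and ${\varprojlim}^1$ of this tower vanish for all $n\geq 2$. Lemma \ref{lemma: milnor} now gives $\FH^n(G,M)=0$ for all $n\geq 3$, so $\Fcd(G)\leq 2$.

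If $\Fcd(G)\leq 1$, then $G$ has rational cohomological dimension at most one. By Dunwoody's theorem \cite{Dunwoody} it acts on a tree with finite stabilizers, which contradicts (2). So $\Fcd(G)=2$.
\end{proof}

\begin{proof}[Proof of the Corollary]
Let $G$ be obtained from a free group of rank two by Theorem A, and suppose that $G\in\HF$. Let $\alpha$ be the least ordinal such that $\mathrm{H}_\alpha\mathfrak{F}$ contains a finite index subgroup $G'$ of $G$. Then $\alpha>0$, so $G'$ acts on a finite dimensional contractible complex $X$ with stabilizers in lower levels. By minimality of $\alpha$, this action has no finite orbit. Up to equivariant homotopy, we may assume that $X$ is a finite dimensional simplicial complex. Serre's construction \cite[VIII.3]{Brown} gives an action of $G$ on $X^{[G:G']}$ with a $G'$-equivariant projection to $X$. Triangulated as the nerve of the product of the face posets, this is a finite dimensional contractible $G$-CW-complex without finite orbits. This contradicts Theorem A.
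\end{proof}

\section{Actions with stabilizers of prime power order}

Recall that $\cd_p(G)$ is the projective dimension of the constant functor $\underline{\F_p}$ among the contravariant functors from the orbit category $\mathcal{O}_{\mF_p}G$ to $\F_p$-vector spaces. We start with a standard observation.

\begin{lemma}\label{lemma: phi}
Let $\Fcd(G)\leq n$. If a $G$-module $M$ is projective over every finite subgroup, then it has projective dimension at most $n$ over $\Z G$.
\end{lemma}
\begin{proof}
Truncating $C_\ast(\underline{E}G)$ in degree $n$ gives a $\Z$-split resolution of $\Z$ by direct summands of permutation modules with finite stabilizers (see \cite{Nucinkis00}). Its tensor product with $M$ is a projective resolution, because $\Z[G/F]\otimes M\cong\mathrm{ind}_F^G M$.
\end{proof}

The next lemma is a $p$-local form of the upper bound in \cite[Th.~A]{Degrijse}, and we use the coresolution from Section 3 of that paper.

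\begin{lemma}\label{lemma: length}
For every group $G$ and prime $p$, one has $\cd_p(G)\leq\Fcd(G)+l_p(G)$.
\end{lemma}
\begin{proof}
We may assume that $d=\Fcd(G)$ and $l=l_p(G)$ are finite. Let $E$ be a classifying space for $\mF_p$ and let $M$ be a functor as above. For $P\in\mF_p$, put $W=N_G(P)/P$, and let $D_PM$ be the functor coinduced from the $W$-module $M(G/P)$. By adjointness,
\[ \mathrm{H}^\ast_{\mF_p}(G,D_PM)=\mathrm{H}^\ast\big(\Hom_{W}(C_\ast(E^P;\F_p),M(G/P))\big). \]
The space $E^P$ is a classifying space for the finite $p$-subgroups of $W$. So the resolution $C_\ast(E^P;\F_p)\to\F_p$ splits over these subgroups and, by averaging, over all finite subgroups of $W$. It is therefore chain homotopy equivalent to $C_\ast(\underline{E}W;\F_p)$. Since $\Fcd(W)\leq d$ by \cite[Lemma~4.3]{Nucinkis00}, the cohomology above vanishes in degrees greater than $d$.

Consider the natural map $M\to\prod_P D_PM$, with one factor for each conjugacy class in $\mF_p$. It is injective. If $M$ vanishes on the subgroups of length less than $t$, then its cokernel vanishes on those of length at most $t$. Iterating, we obtain a coresolution of $M$ of length at most $l$ by functors without cohomology above degree $d$. Dimension shifting completes the proof.
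\end{proof}

\begin{proof}[Proof of Theorem B]
Let $X$ be a contractible $G$-CW-complex of dimension $n$ with stabilizers of prime power order. Then $\Fcd(G)\leq n$ by \cite{KW}. By Smith theory, $G/P\mapsto C_\ast(X^P;\F_p)$ is a resolution of $\underline{\F_p}$. An orbit of cells with stabilizer in $\mF_p$ contributes a free functor. An orbit with stabilizer of order prime to $p$ contributes a direct summand of the free functor based at the trivial subgroup. Hence $\cd_p(G)\leq n$.

Conversely, let $n\geq 2$ be an upper bound for $\Fcd(G)$ and all $\cd_p(G)$. Fix $p$ and let $Y$ be the $n$-skeleton of a classifying space for $\mF_p$. The functor $G/P\mapsto\mathrm{H}_n(Y^P;\F_p)$ is projective. By the Eilenberg swindle, we can make it free by attaching orbits of $n$-cells along constant maps. Each $Y^P$ is $n$-dimensional and $(n-1)$-connected, so the elements of a basis are represented by maps $S^n\to Y^P$. Attach cells $G/P\times D^{n+1}$ along these maps. We obtain a complex $X_p$ of dimension at most $n+1$, with stabilizers in $\mF_p$, such that $X_p^P$ is $\F_p$-acyclic for all $P\in\mF_p$.

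Now attach free orbits of cells of dimension at most $n+1$ to $\coprod_pX_p$, so as to obtain an $n$-connected complex $Z$. The $G$-module $M=\mathrm{H}_{n+1}(Z)$ is free as an abelian group. Let $P$ be a non-trivial finite $p$-subgroup. It acts freely outside
\[ Z_P=\bigcup_{1\neq Q\leq P}X_p^Q. \]
This subcomplex is $\F_p$-acyclic, because all intersections of the sets $X_p^Q$ are. So $C_\ast(Z,Z_P;\F_p)$ is a complex of free $\F_pP$-modules whose only homology is $M/pM$, in its top degree. Hence $M/pM$ is projective over $\F_pP$. This holds for all $p$ and $P$, so $M$ is cohomologically trivial over every finite subgroup of $G$. By Rim's theorem \cite[VI.8]{Brown}, it is projective over every finite subgroup.

By Lemma \ref{lemma: phi} and the Eilenberg swindle, $M$ has a free $\Z G$-resolution of length at most $n$. The Hurewicz theorem lets us realize this resolution by attaching free orbits of cells to $Z$. The result is contractible, has dimension at most $2n+2$, and has stabilizers of prime power order. The remaining statements follow from Lemma \ref{lemma: length}.
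\end{proof}

By Theorem B, the conjectures of Kropholler--Mislin and of Nucinkis are equivalent for groups with $\sup_pl_p(G)<\infty$. The fillings in Proposition \ref{prop: finite} give no control over $l_p$, so the following case is left open.

\begin{question}\rm
Is there a group $G$ with $\Fcd(G)<\infty$ and $\ugd(G)=\infty$ whose finite subgroups all have square-free order? By Theorem B, such a group would be a counterexample to the Kropholler--Mislin conjecture.
\end{question}

\begin{thebibliography}{99}
\bibitem{Agol} I. Agol, \emph{The virtual Haken conjecture}, with an appendix by I. Agol, D. Groves and J. Manning, Doc. Math. 18 (2013).
\bibitem{AGM} I. Agol, D. Groves and J. Manning, \emph{An alternate proof of Wise's malnormal special quotient theorem}, Forum Math. Pi 4 (2016).
\bibitem{Arenas} M. Arenas, \emph{A cubical Rips construction}, Algebr. Geom. Topol. 24 (2024).
\bibitem{ABJLMS} G. Arzhantseva, M. R. Bridson, T. Januszkiewicz, I. J. Leary, A. Minasyan and J. \'{S}wi\k{a}tkowski, \emph{Infinite groups with fixed point properties}, Geom. Topol. 13 (2009).
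\bibitem{AMO} G. Arzhantseva, A. Minasyan and D. Osin, \emph{The SQ-universality and residual properties of relatively hyperbolic groups}, J. Algebra 315 (2007).
\bibitem{Bowditch} B. H. Bowditch, \emph{Relatively hyperbolic groups}, Internat. J. Algebra Comput. 22 (2012).
\bibitem{Brown} K. S. Brown, \emph{Cohomology of groups}, Graduate Texts in Mathematics 87, Springer, 1982.
\bibitem{CS} P.-E. Caprace and M. Sageev, \emph{Rank rigidity for CAT(0) cube complexes}, Geom. Funct. Anal. 21 (2011).
\bibitem{Coulon} R. Coulon, \emph{On the geometry of Burnside quotients of torsion free hyperbolic groups}, Internat. J. Algebra Comput. 24 (2014).
\bibitem{Davis} M. W. Davis, \emph{The geometry and topology of Coxeter groups}, Princeton University Press, 2008.
\bibitem{Degrijse} D. Degrijse, \emph{Bredon cohomological dimensions for proper actions and Mackey functors}, arXiv:1305.1227.
\bibitem{Dunwoody} M. J. Dunwoody, \emph{Accessibility and groups of cohomological dimension one}, Proc. London Math. Soc. 38 (1979).
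\bibitem{FW} D. Futer and D. T. Wise, \emph{Cubulating random quotients of hyperbolic cubulated groups}, Trans. Amer. Math. Soc. Ser. B 11 (2024).
\bibitem{Gandini} G. Gandini, \emph{Cohomological invariants and the classifying space for proper actions}, Groups Geom. Dyn. 6 (2012).
\bibitem{GN} G. Gandini and B. E. A. Nucinkis, \emph{Some $\mathrm{H}_1\mathfrak{F}$-groups with unbounded torsion and a conjecture of Kropholler and Mislin}, arXiv:1206.2631.
\bibitem{Gitik} R. Gitik, \emph{Ping-pong on negatively curved groups}, J. Algebra 217 (1999).
\bibitem{GMRS} R. Gitik, M. Mitra, E. Rips and M. Sageev, \emph{Widths of subgroups}, Trans. Amer. Math. Soc. 350 (1998).
\bibitem{Haglund} F. Haglund, \emph{Finite index subgroups of graph products}, Geom. Dedicata 135 (2008).
\bibitem{HW} F. Haglund and D. T. Wise, \emph{Special cube complexes}, Geom. Funct. Anal. 17 (2008).
\bibitem{Kropholler} P. H. Kropholler, \emph{On groups of type $(FP)_\infty$}, J. Pure Appl. Algebra 90 (1993).
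\bibitem{KM} P. H. Kropholler and G. Mislin, \emph{Groups acting on finite dimensional spaces with finite stabilizers}, Comment. Math. Helv. 73 (1998).
\bibitem{KW} P. H. Kropholler and C. T. C. Wall, \emph{Group actions on algebraic cell complexes}, Publ. Mat. 55 (2011).
\bibitem{LN} I. J. Leary and B. E. A. Nucinkis, \emph{On groups acting on contractible spaces with stabilizers of prime-power order}, J. Group Theory 13 (2010).
\bibitem{Luck} W. L\"{u}ck, \emph{The type of the classifying space for a family of subgroups}, J. Pure Appl. Algebra 149 (2000).
\bibitem{Nucinkis99} B. E. A. Nucinkis, \emph{Cohomology relative to a $G$-set and finiteness conditions}, Topology Appl. 92 (1999).
\bibitem{Nucinkis00} B. E. A. Nucinkis, \emph{Is there an easy algebraic characterisation of universal proper $G$-spaces?}, Manuscripta Math. 102 (2000).
\bibitem{Olshanskii} A. Yu. Ol'shanskii, \emph{On residualing homomorphisms and $G$-subgroups of hyperbolic groups}, Internat. J. Algebra Comput. 3 (1993).
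\bibitem{Osajda} D. Osajda, \emph{A construction of hyperbolic Coxeter groups}, Comment. Math. Helv. 88 (2013).
\bibitem{Osin06} D. V. Osin, \emph{Elementary subgroups of relatively hyperbolic groups and bounded generation}, Internat. J. Algebra Comput. 16 (2006).
\bibitem{Osin07} D. V. Osin, \emph{Peripheral fillings of relatively hyperbolic groups}, Invent. Math. 167 (2007).
\bibitem{SJG} S. St John-Green, \emph{Cohomological finiteness conditions for Mackey and cohomological Mackey functors}, arXiv:1310.6262.
\bibitem{Talelli} O. Talelli, \emph{On groups of type $\Phi$}, Arch. Math. 89 (2007).
\bibitem{Wise} D. T. Wise, \emph{The structure of groups with a quasiconvex hierarchy}, Annals of Mathematics Studies 209, Princeton University Press, 2021.
\end{thebibliography}
\end{document}
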